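# An exact entropy–volume identity for $C^r$ maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zang proved that $h_{\rm top}(f)=\lim\frac1n\log\int\|Df^n\|$ for $C^r$ surface diffeomorphisms with $h_{\rm top}(f)\ge\lambda(f)/r$. We prove an identity between entropy and volume growth for every $C^r$ map of a closed manifold, with no assumption on dimension, invertibility or entropy. It sharpens Yomdin's inequality for disks of every dimension. It also extends Zang's formula to interval maps, to diffeomorphisms of 3-manifolds and, with a modified threshold, to all dimensions. Examples show that the constant $1/r$ is optimal and that the threshold must be modified from dimension 4 on.

## 1. Results

### Notation

Let $r>1$ be real, and write $r=m+\alpha$ with $m\in\mathbb N$ and $0<\alpha\le1$. Let $M\subset\mathbb R^D$ be a closed smooth manifold, not necessarily connected. In Theorem 1 and its proof we also allow $M=[0,1]$. For a $C^r$ map $f:M\to M$ put
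$$h=h_{\rm top}(f),\qquad \lambda=\lambda(f)=\lim_n\tfrac1n\log^+\|Df^n\|_\infty .$$

For a map $g$ on a convex set, put
$$|g|_r=\max\{\|Dg\|_\infty,\dots,\|D^mg\|_\infty,\operatorname{Hol}_\alpha(D^mg)\},\qquad \|g\|_r=\max\{\|g\|_\infty,|g|_r\},$$
where $\operatorname{Hol}_\alpha$ is the Hölder constant. Let $I=[0,1]$. A *unit $k$-disk* is a $C^r$ map $\sigma:I^k\to M$ with $|\sigma|_r\le1$. It need not be an immersion. Restricting a map to a subcube of side $1/L$ and rescaling divides $|\cdot|_r$ by at least $L$. We call this *subdivision*.

Put $\operatorname{Vol}(\sigma)=\int_{I^k}\|\wedge^kD\sigma\|$. Let $N(\sigma,n,\varepsilon)$ be the least number of sets of diameter at most $\varepsilon$, for the distance $\max_{0\le i\le n}|f^ix-f^iy|$, that cover $\sigma(I^k)$. With suprema over unit $k$-disks, define
$$v_k=\limsup_n\tfrac1n\log\sup_\sigma\operatorname{Vol}(f^n\sigma),\qquad H_k=\lim_{\varepsilon\to0}\limsup_n\tfrac1n\log\sup_\sigma N(\sigma,n,\varepsilon).$$
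The $H_k$ are Buzzi's uniform dimensional entropies [Buz09]. We have $v_0=0$ and $0=H_0\le H_1\le\dots\le h$. Finally, write $\|\wedge A\|=\max_k\|\wedge^kA\|$.

### Previously known results

Yomdin [Y87] (see also [Gro, Buz09]) proved
$$v_k\le H_k+k\lambda/r\le h+k\lambda/r .$$
Newhouse [New] proved $h\le\max_kv_k$. For $C^r$ diffeomorphisms, Przytycki [Prz] proved
$$h\le\liminf_n\tfrac1n\log\int_M\|\wedge Df^n_x\|\,dx. \tag{1}$$
(For the $\liminf$ form, see the closing remark of [Prz], and [Z1, §1.2].) Kozlovski [Koz] proved that for $C^\infty$ maps
$$h=\lim_n\tfrac1n\log\int_M\|\wedge Df^n_x\|\,dx. \tag{2}$$

For $C^r$ diffeomorphisms of surfaces, Zang [Z1] bounded the growth of uniformly nondegenerate embedded curves by $\max\{h,\lambda/r\}$. He deduced (2), with $\|Df^n\|$ as integrand, when $h\ge\lambda/r$. He raised the questions of higher dimensions, of interval maps, of degenerate curves, and of the sharpness of the threshold.

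To my knowledge these are the best general results. Other versions of (2) in finite smoothness assume a dominated splitting; see [Z2] and its references. The recent higher-dimensional works [BLT, DL] use entropy gaps for different purposes, namely continuity of Lyapunov exponents and strong positive recurrence.

### New results

**Theorem 1.** *For every $C^r$ map $f:M\to M$ and every $k\ge0$,*
$$\boxed{\ \max_{0\le j\le k}\Big(v_j-\frac{j\lambda}{r}\Big)=\max_{0\le j\le k}\Big(H_j-\frac{j\lambda}{r}\Big).\ }$$

Define a nondecreasing sequence of thresholds by $\Theta_0(f)=0$ and
$$\Theta_k(f)=\max_{0\le j<k}\{H_j+(k-j)\lambda/r\}.$$
Thus $\Theta_1=\lambda/r$. By Theorem 1, replacing $H_j$ by $v_j$ does not change $\Theta_k$. Replacing it by $\lim\frac1n\log\|\wedge^jDf^n\|_\infty$ therefore gives an upper bound that involves only the derivative.

**Corollary 2.** *Let $f$ be a $C^r$ map and $k\ge1$.*

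(a) $v_k\le\max\{H_k,\Theta_k\}\le\max\{h,\lambda/r\}+(k-1)\lambda/r$.

(b) *If $\lambda>0$, then $v_1=\max\{H_1,\lambda/r\}$. If moreover $f$ is a surface diffeomorphism, then $v_1=\max\{h,\lambda/r\}$.*

(c) *Let $\varrho_k$ be the spectral radius of $f$ on the $k$-th real homology. If $\log\varrho_k>\Theta_k$, then Shub's inequality $h\ge\log\varrho_k$ holds.*

(d) *If $M=[0,1]$ and $h\ge\lambda/r$, then $h=\lim\frac1n\log^+\int_0^1|(f^n)'|$.*

Part (a) removes a full term $\lambda/r$ from the bound $h+k\lambda/r$ whenever $h\ge\lambda/r$. Part (d) answers Question 5 of [Z1].

**Theorem 3.** *Let $f$ be a $C^r$ diffeomorphism of a closed $d$-manifold, and put*
$$\Theta=\min_{u+s=d-1}\max\{\Theta_u(f),\Theta_s(f^{-1})\}.$$
*Then $\limsup\frac1n\log\int_M\|\wedge Df^n\|\le\max\{h,\Theta\}$, and (2) holds whenever $h\ge\Theta$. In particular, (2) holds:*

- *for $d=3$, if $h\ge\max\{\lambda(f),\lambda(f^{-1})\}/r$;*
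- *for $d=2$, also with $\|Df^n\|$ as integrand, if $h\ge\min\{\lambda(f),\lambda(f^{-1})\}/r$.*

The case $d=2$ is Zang's theorem applied to $f$ or $f^{-1}$. Our proof is independent of his.

**Theorem 4.** *For all $r>1$ and $\lambda>0$ there is a $C^r$ diffeomorphism $f$ of $S^2$ with*
$$h_{\rm top}(f)=0,\qquad\lambda(f)=\lambda(f^{-1})=\lambda,\qquad\lim_n\tfrac1n\log\int\|Df^n\|=\lambda/r.$$
*Consequently:*

(a) *The two explicit thresholds in Theorem 3 cannot be multiplied by any constant less than 1.*

(b) *In every dimension $d\ge4$, (2) fails for some $C^r$ diffeomorphism $g$ with $h_{\rm top}(g)=\lambda(g)=\lambda(g^{-1})>0$.*

(c) *No term can be omitted from the bound $v_k\le\max_{j\le k}\{H_j+(k-j)\lambda/r\}$.*

The method also answers a question of Buzzi [Buz09, §4.1], who asked for the inequality $\le$ in the next theorem. With suprema over all $C^\infty$ maps $\sigma:I^k\to M$, put
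$$h_k=\sup_\sigma h_{\rm top}(f,\sigma(I^k)),\qquad \gamma_k=\sup_\sigma\limsup_n\tfrac1n\log\operatorname{Vol}(f^n\sigma).$$

**Theorem 5.** *If $f$ is $C^\infty$, then $h_k=\max_{0\le j\le k}\gamma_j$ for every $k$.*

### Method and credits

We count Yomdin–Gromov reparametrizations, as in Buzzi's resolution entropy [Buz09], but for an exponentially weighted Bowen metric. Balls of this metric have subexponential complexity (§3). Nearly critical points of a $k$-disk then cost at most the $(k-1)$-dimensional rate plus one term $\lambda/r$ (§4). This is a dynamical analogue of Yomdin's quantitative Sard theorem [Y83]. The remaining points are counted either by volume or by entropy (§5). Separating two kinds of times in this way is an idea of Buzzi–Crovisier–Sarig [BCS] and Burguet [Bur24], also used in [Z1].

A semialgebraic set has *complexity at most $\delta$* if it is a Boolean combination of at most $\delta$ sign conditions on polynomials of degree at most $\delta$. Theorem 1 uses only the following external result.

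**Algebraic lemma** ([Y87, Gro]; complete proofs in [Bur08, PW]). *Let $R\ge1$ be an integer. A compact semialgebraic set $Y\subset[-1,1]^N$ of dimension at most $j\le N$ and complexity at most $\delta$ is covered by the images of at most $C(N,\delta,R)$ maps $\phi:I^j\to Y$ of class $C^R$ whose derivatives of orders $1,\dots,R$ have norm at most 1.*

Versions stated on open cubes give this one, by using order $R+1$ and extending by continuity.

## 2. Weighted metrics and charts

In §§2–5 we fix a $C^r$ map $F:\mathbb R^D\to\mathbb R^D$ with $F(M)\subset M$ and $|F|_r<\infty$. We also fix numbers with
$$\|DF\|_\infty\le\Lambda,\qquad 1<K\le\Lambda<K^r,\qquad a=\log K.$$
In these sections $v_k$ and $H_k$ refer to $F|_M$. Constants may depend on these data and on $k$, but never on the disk.

For a $k$-disk $\sigma$ and a vector $\xi$ at $t\in I^k$, put
$$\|\xi\|_n=\max\Big\{K^n|\xi|,\ \max_{0\le i\le n}K^{n-i}|D(F^i\sigma)_t\xi|\Big\}.$$
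Let $d_n$ be the associated length metric on $I^k$, and let $B_n(t,\rho)$ be its closed balls. We add a superscript $\sigma$ when needed. By definition,
$$Kd_n\le d_{n+1}\le\Lambda d_n,\qquad |t-t'|\le K^{-n}d_n(t,t'),\qquad|F^i\sigma t-F^i\sigma t'|\le K^{i-n}d_n(t,t')$$
for $0\le i\le n$. For a unit disk, $d_0$ is the Euclidean metric.

Let $\sigma$ be a unit $k$-disk. An *$n$-chart of dimension $j$* is a $C^r$ map $\psi:I^j\to I^k$ such that

- $\|D\psi\,\xi\|_n\le|\xi|$ for all tangent vectors $\xi$;
- $F^n\sigma\psi$ is a unit $j$-disk.

The image of such a chart has $d_n$-diameter at most $\sqrt j$. Charts have dimension $k$ unless otherwise stated.

Let $c_n(A)$ be the least number of $n$-charts whose images cover $A\subset I^k$, and put $W_k(n)=\sup_\sigma c_n(I^k)$. This number is finite by subdivision, and $W_k(0)=W_0(n)=1$.

If $\psi$ is an $n$-chart and $\tau=F^n\sigma\psi$, then $\|D\psi\,\xi\|^\sigma_{n+L}\le\|\xi\|_L^\tau$. So composing $\psi$ with an $L$-chart for $\tau$ gives an $(n+L)$-chart for $\sigma$. This proves the following.

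**Refinement.** *The image of an $n$-chart of dimension $j$ is covered by at most $W_j(L)$ $(n+L)$-charts of dimension $j$.*

In particular $W_k$ is submultiplicative. Thus $w_k=\lim\frac1n\log W_k(n)\ge0$ exists, and $w_0=0$.

**Proposition 6.** *For $k\ge1$,*
$$\max\{v_k,H_k\}\le w_k\le\max\big\{\min\{v_k,H_k\},\ w_{k-1}+a\big\}.$$

The first inequality is immediate. Each $n$-chart contributes at most 1 to $\operatorname{Vol}(F^n\sigma)$, by the area formula. It contributes at most $\lceil\sqrt k/\varepsilon\rceil^k$ to $N(\sigma,n,\varepsilon)$. The second inequality is proved in §5.

**Proof of Theorem 1 from Proposition 6.** By induction on $j$,
$$\max\{v_j,H_j\}-ja\le w_j-ja\le\max_{i\le j}\big(\min\{v_i,H_i\}-ia\big).$$
Hence
$$\max_{j\le k}(v_j-ja)=\max_{j\le k}(H_j-ja).\tag{3}$$

For $q\ge1$, the map $f^q$ has an extension $F$ as above with $\Lambda=C_M\max\{1,\|Df^q\|_\infty\}$, where $C_M\ge2$ does not depend on $q$. To construct it, compose $f^q$ with a tubular retraction $\pi$ onto $M$ and multiply by a fixed cutoff. For the interval, extend the derivative with compact support and integrate.

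Passing from $f$ to $f^q$ multiplies $v_j$ and $H_j$ by $q$, since $f$ is Lipschitz. In (3), let $K\downarrow\Lambda^{1/r}$, divide by $q$, and let $q\to\infty$. ∎

## 3. Weighted balls have subexponential complexity

We begin with Yomdin's argument for nearly linear polynomial maps.

**Lemma 7.** *Given $N,\delta$ and $\eta>0$, there are $\varepsilon_*>0$ and $b\ge2$ with the following property. Let $P_0,\dots,P_n$ be composable polynomial maps of degree at most $m$, between Euclidean spaces of dimension at most $N$, with*
$$P_i(0)=0,\qquad\|DP_i(0)\|\le\Lambda,\qquad\|D^sP_i(0)\|\le\varepsilon_*\quad(s\ge2).$$
*Put $p_i=P_i\circ\dots\circ P_0$ and $p_{-1}=\mathrm{id}$. Let $Y$ be a compact semialgebraic subset of the unit ball, of dimension at most $j\le N$ and complexity at most $\delta$. Then*
$$Y'=\{y\in Y:|p_i(y)|\le2\text{ for all }i\}$$
*is covered by at most $be^{\eta n}$ maps $\phi:I^j\to Y$ of class $C^r$ with $\|p_i\phi\|_r\le b$ for $-1\le i\le n$.*

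**Proof.** Choose an integer $R\ge r+1$ with $\Lambda^{N/R}\le e^{\eta/2}$. In this proof, $C$ denotes constants depending only on $N$ and $R$. Let $q$ be a large integer, fixed below. Choose $\varepsilon_*$ so small that every composition $G$ of at most $q$ maps as in the statement has $|G|_R\le2\Lambda^q$ on the ball of radius $2+\sqrt N$. This is possible by continuity, since the maps are linear when $\varepsilon_*=0$.

For each $l$ with $lq\le n+1$, we construct a cover of $Y'$ by $C^R$ maps $\phi:I^j\to Y$ such that
$$|p_{iq-1}\phi|_R\le1\qquad(0\le i\le l).$$
We always discard maps whose image misses $Y'$. Thus these maps $p_{iq-1}\phi$ take values in the ball of radius $2+\sqrt N$. The algebraic lemma gives the cover for $l=0$.

Let $\phi$ belong to the cover at stage $l$. The chain rule gives $|p_{(l+1)q-1}\phi|_R\le C\Lambda^q$. Subdivide $I^j$ into at most $C\Lambda^{qN/R}$ cubes, so that each rescaled restriction $g$ of $p_{(l+1)q-1}\phi$ satisfies $\|g-p\|_R\le1$, where $p$ is a Taylor polynomial of $g$ of degree $R-1$.

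At parameters corresponding to points of $Y'$ we have $|p|\le3$. Apply the algebraic lemma to
$$\{(u,p(u)/3):u\in I^j,\ |p(u)|\le3\}.$$
It covers these parameters by at most $C$ maps $\chi:I^j\to I^j$ with $|\chi|_R\le1$ and $|p\chi|_R\le3$. Then $|g\chi|_R\le C$. The previously controlled maps also have seminorm at most $C$ after this reparametrization. A further subdivision into at most $C$ cubes restores all the bounds to 1.

Each stage multiplies the number of maps by at most $C\Lambda^{qN/R}$. We fix $q$ so large that this is at most $e^{\eta q}$. At the last stage, each $p_i\phi$ is a controlled map followed by fewer than $q$ of the polynomial maps. Its $C^R$ norm is therefore uniformly bounded. ∎

**Lemma 8.** *Given $\eta,\rho>0$ and $\delta$, there is $C$ with the following property. Let $\sigma$ be a unit $k$-disk, $n\ge0$ and $t_0\in I^k$. Let $Y\subset I^k$ be compact and semialgebraic, of dimension at most $j\le k$ and complexity at most $\delta$. Then $Y\cap B_n(t_0,\rho)$ is covered by at most $Ce^{\eta n}$ $n$-charts of dimension $j$.*

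**Proof.** It suffices to treat one small radius $\varepsilon$, which may depend on $\eta$ and $\delta$. Indeed, choose $n_0$ with $\rho K^{-n_0}\le\varepsilon$. For $n\ge n_0$ we have $B_n(t_0,\rho)\subset B_{n-n_0}(t_0,\varepsilon)$, and we apply refinement. For $n<n_0$ we cover $I^k$ by boundedly many $d_0$-balls of radius $\varepsilon$ and apply refinement.

*Rescaling.* Put $x_i=F^i\sigma(t_0)$ and $\varepsilon_i=\varepsilon K^{i-n}$. Define
$$G_0(y)=\frac{\sigma(t_0+\varepsilon_0y)-x_0}{\varepsilon_0},\qquad G_i(y)=\frac{F(x_{i-1}+\varepsilon_{i-1}y)-x_i}{\varepsilon_i}\quad(1\le i\le n).$$
The domain of $G_0$ is the convex set $\Omega=(I^k-t_0)/\varepsilon_0$. Let $P_i$ be the Taylor polynomial of $G_i$ at 0 of degree $m$. Then $P_i(0)=0$ and
$$\|DP_i(0)\|\le\Lambda/K,\qquad\|D^sP_i(0)\|\le C\varepsilon\quad(s\ge2),\qquad\operatorname{Hol}_\alpha(D^mG_i)\le C\varepsilon_i^{r-1}.$$
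Put $g_i=G_i\circ\dots\circ G_0$, $p_i=P_i\circ\dots\circ P_0$ and $g_{-1}=p_{-1}=\mathrm{id}$.

The set $\widetilde Y=\{y:|y|\le1,\ t_0+\varepsilon_0y\in Y\}$ has complexity bounded in terms of $\delta$. Let $b$ and $\varepsilon_*$ be the corresponding constants of Lemma 7. They do not depend on $\varepsilon$. We require $C\varepsilon\le\varepsilon_*$.

*Claim.* If $\varepsilon$ is small enough, the following holds for every $C^r$ map $\phi:I^j\to\Omega$. Suppose that $\|p_i\phi\|_r\le b$ for all $-1\le i\le n$, or that $\|g_i\phi\|_r\le b$ for all $-1\le i\le n$. Then
$$e_i:=\|g_i\phi-p_i\phi\|_r\le1\quad\text{for all }i.$$

We have $e_{-1}=0$. Suppose $e_l\le1$ for $l<i$. Then $g_{i-1}\phi$ and $p_{i-1}\phi$ both have norm at most $b+1$. Write
$$g_i\phi-p_i\phi=\big[P_i(g_{i-1}\phi)-P_i(p_{i-1}\phi)\big]+(G_i-P_i)(g_{i-1}\phi).$$
In the bracket, the linear part of $P_i$ contributes at most $(\Lambda/K)e_{i-1}$. The nonlinear part contributes at most $C_b\varepsilon e_{i-1}$, because multiplication is bounded in $C^r$. By Taylor's formula, $G_i-P_i$ has $C^r$ norm at most $C_b\varepsilon_i^{r-1}$ on the part of its domain where $|y|\le b+1$. The chain rule now gives
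$$e_i\le(\Lambda/K+C_b\varepsilon)e_{i-1}+C_b\varepsilon_i^{r-1}.$$

Since $\Lambda<K^r$, we can fix $\mu$ with $\Lambda/K<\mu<K^{r-1}$. For small $\varepsilon$, independently of $n$,
$$e_i\le C_b\sum_{l=0}^i\mu^{i-l}\varepsilon_l^{r-1}\le\frac{C_b\,\varepsilon^{r-1}}{1-\mu K^{1-r}}\le1.$$
This proves the claim.

*Conclusion.* If $t_0+\varepsilon_0y\in Y\cap B_n(t_0,\varepsilon)$, then $y\in\widetilde Y$ and $|g_i(y)|\le1$ for all $i$. The claim, applied to a constant map, gives $|p_i(y)|\le2$.

Lemma 7 covers these points $y$ by at most $be^{\eta n}$ maps $\phi:I^j\to\widetilde Y$ with $\|p_i\phi\|_r\le b$. The claim then gives $\|g_i\phi\|_r\le b+1$. For $\psi=t_0+\varepsilon_0\phi$ this yields
$$\|D\psi\,\xi\|_n\le\varepsilon(b+1)|\xi|,\qquad|F^n\sigma\psi|_r\le\varepsilon(b+1).$$
So $\psi$ is an $n$-chart once $\varepsilon\le1/(b+1)$. ∎

## 4. Nearly critical points

Write $s_{\min}(A)=\min_{|\xi|=1}|A\xi|$. For a unit $k$-disk $\sigma$ with $k\ge1$, put
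$$Z_\theta(\sigma)=\{t\in I^k:\ s_{\min}(D\sigma_t)\le\theta\ \text{ or }\ \operatorname{dist}(t,\partial I^k)\le\theta\}.$$

**Lemma 9.** *Let $\beta>w_{k-1}+a$. For all sufficiently large $T$, with $\theta=K^{-rT}$, every unit $k$-disk satisfies $c_T(Z_\theta(\sigma))\le e^{\beta T}$.*

**Proof.** Put $Z=Z_\theta(\sigma)$ and $\rho=1+\sqrt k$. Choose $\omega>0$ with $(\Lambda/K)^{1+\omega}\le K^{r-1}$. We first prove the following.

*Claim.* For each $\eta>0$ there is $C_\eta$ such that, whenever $n\le n'\le\min\{T,(1+\omega)n\}$, each set $Z\cap B_n(t_0,\rho)$ is covered by at most
$$C_\eta e^{\eta n}K^{n'-n}W_{k-1}(n'-n)$$
balls $B_{n'}(\cdot,\rho)$.

*Step 1: vector fields along which $\sigma$ is almost constant.* Let $P$ be the Taylor polynomial of $\sigma$ at $t_0$ of degree $m$. Put
$$Q=\{t\in I^k:|t-t_0|\le(\rho+1)K^{-n}\},\qquad\vartheta=\big((\rho+1)K^{-n}\big)^{r-1}.$$
Then $\theta\le\vartheta$, and $\|D\sigma-DP\|\le\vartheta$ on $Q$. Consider the positive definite polynomial matrix
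$$S(t)=\mathrm{Id}+\vartheta^{-2}(DP_t)^\top DP_t .$$
With $\mathbf e_1,\dots,\mathbf e_k$ the standard basis, define
$$U_i=\{t\in\mathbb R^k:(S^{-1})_{ii}>1/(9k)\},\qquad\xi_i=S^{-1}\mathbf e_i/(S^{-1})_{ii}.$$

If $t\in Q$ and $s_{\min}(D\sigma_t)\le\theta$, then $S(t)$ has an eigenvalue at most 5. So $\operatorname{tr}S(t)^{-1}\ge1/5$, and $t$ lies in some $U_i$.

The smooth vector field $\xi_i$ has $i$-th coordinate 1, and $\langle S\xi_i,\xi_i\rangle=1/(S^{-1})_{ii}<9k$ on $U_i$. Hence
$$|\xi_i|\le3\sqrt k\ \text{ on }U_i,\qquad|D\sigma\,\xi_i|\le6\sqrt k\,\vartheta\ \text{ on }U_i\cap Q.$$
By the choice of $\omega$, we have $\Lambda^{n'}K^{-(r-1)n}\le K^{n'}$. Therefore, on $U_i\cap Q$,
$$\|\xi_i\|_{n'}\le\max\{K^{n'}|\xi_i|,\ \Lambda^{n'}|D\sigma\,\xi_i|\}\le C_0K^{n'},\qquad C_0=6\sqrt k(\rho+1)^{r-1}.\tag{4}$$

*Step 2: moving to a hypersurface.* Put $\ell=K^{-n'}/C_0$. Let $\Sigma$ be the intersection of $I^k$ with the union of the following sets:

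- the boundary $\partial I^k$;
- the hyperplanes $\{t_i=l\ell\}$, for $l\in\mathbb Z$ and $1\le i\le k$;
- for each $i$ with $U_i\ne\emptyset$, the zero set of $9k\operatorname{adj}(S)_{ii}-\det S$.

The last polynomial is positive exactly on $U_i$. So it is nonzero, and its zero set contains $\partial U_i$. Each piece of $\Sigma$ thus has dimension at most $k-1$ and complexity bounded in terms of $k$ and $r$. At most $CK^{n'-n}$ pieces meet $Q$.

We show that every $t\in Z\cap B_n(t_0,\rho)$ is within $d_{n'}$-distance 1 of $\Sigma$. If $\operatorname{dist}(t,\partial I^k)\le\theta$, this follows from $\Lambda^{n'}\theta\le1$.

Otherwise $t$ lies in some $U_i$. Follow the integral curve of $\xi_i$ from $t$ until it first meets $\Sigma$. Until then it stays in $U_i\cap I^k$. Its $i$-th coordinate grows at unit speed, so it meets $\Sigma$ within time $\ell$. Its Euclidean length is at most $3\sqrt k\,\ell\le K^{-n}$, so it stays in $Q$. By (4), its $d_{n'}$-length is at most 1.

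*Step 3: counting.* The points of $\Sigma$ so obtained lie in $B_n(t_0,\rho+1)\subset Q$. Apply Lemma 8 with $j=k-1$ to each piece of $\Sigma$ that meets $Q$, and then apply refinement. This covers those points by at most $C_\eta e^{\eta n}K^{n'-n}W_{k-1}(n'-n)$ $n'$-charts of dimension $k-1$. The $d_{n'}$-neighbourhood of radius 1 of each chart image lies in a ball of radius $\rho$. This proves the claim.

*Step 4: iteration.* Fix $\kappa\in(0,1)$ and put
$$n_0=\lceil\kappa T\rceil,\qquad n_{i+1}=\min\{T,\ n_i+\lfloor\omega n_0\rfloor\}.$$
For large $T$ this sequence reaches $T$ in at most $J$ steps, where $J$ depends only on $\kappa$ and $\omega$.

Cover $I^k$ by at most $W_k(1)^{n_0}$ balls $B_{n_0}(\cdot,\rho)$. Apply the claim at each step, using $W_{k-1}(L)\le C_\eta e^{(w_{k-1}+\eta)L}$. Finally, cover each resulting $d_T$-ball by charts, using Lemma 8 with $Y=I^k$. After enlarging $C_\eta$, we obtain
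$$c_T(Z)\le W_k(1)^{\lceil\kappa T\rceil}\,(C_\eta e^{\eta T})^{J+1}\,e^{(w_{k-1}+a+\eta)T}.$$
Choose $\kappa$ small, then $\eta$ small, then $T$ large. ∎

## 5. Proof of Proposition 6

Fix $\beta>w_{k-1}+a$, and take $T$ and $\theta$ as in Lemma 9. Put $W=W_k(T)$, and let $\sigma$ be a unit $k$-disk.

Call $t\in I^k$ *regular at time $n$* if $t=\psi(u)$ for some $n$-chart $\psi$ and some $u\notin Z_\theta(F^n\sigma\psi)$. This notion does not depend on any choice of cover. For $A\subset I^k$,
$$c_{n+T}(A)\le\begin{cases}W\,c_n(A)&\text{always},\\ e^{\beta T}c_n(A)&\text{if no point of $A$ is regular at time $n$.}\end{cases}\tag{5}$$
The first bound is refinement. In the second case, $\psi^{-1}(A)\subset Z_\theta(F^n\sigma\psi)$ for every $n$-chart $\psi$, and we compose $\psi$ with the charts given by Lemma 9.

**Lemma 10.** *There are $\rho,c>0$, depending only on $\theta,k,r$, such that if $t$ is regular at time $n$, then:*

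(i) *$B_n(t,\rho)$ lies in the image of one $n$-chart;*

(ii) *$d_n(t,t')\le\frac2\theta|F^n\sigma t-F^n\sigma t'|$ for all $t'\in B_n(t,\rho)$;*

(iii) *$\int_{B_n(t,\rho/2)}\|\wedge^kD(F^n\sigma)\|\ge c$.*

**Proof.** Take $\psi$ and $u$ as in the definition, and put $\tau=F^n\sigma\psi$. Choose $s\in(0,\theta)$ with $s^{\min\{1,r-1\}}\le\theta/2$. The closed Euclidean ball $\Delta$ of radius $s$ about $u$ lies in the interior of $I^k$. On $\Delta$ we have $\|D\tau-D\tau_u\|\le\theta/2$, and hence
$$s_{\min}(D\tau)\ge\theta/2,\qquad|\tau u'-\tau u''|\ge\tfrac\theta2|u'-u''|.$$

It follows that $\psi$ is injective on $\Delta$ and has invertible derivative there. So $O=\psi(\operatorname{int}\Delta)$ is open, and $\partial O\subset\psi(\partial\Delta)$. Every path from $t$ to $\psi(\partial\Delta)$ has $d_n$-length at least $\theta s/2$. With $\rho=\theta s/4$ we get $B_n(t,\rho)\subset O$, which proves (i).

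For $t'=\psi(u')$ with $u'\in\Delta$, we have $d_n(t,t')\le|u-u'|\le\frac2\theta|\tau u-\tau u'|$. This proves (ii).

Finally, $\psi$ maps the Euclidean ball of radius $\rho/2$ about $u$ injectively into $B_n(t,\rho/2)$, and $\|\wedge^kD\tau\|\ge(\theta/2)^k$ on that ball. A change of variables proves (iii). ∎

### The bound by volume

Among the points regular at time $n$, take a maximal set with mutual $d_n$-distances greater than $\rho$. By (iii) it has at most $\operatorname{Vol}(F^n\sigma)/c$ elements. By (i), that many $n$-charts cover all points regular at time $n$.

Now classify the points of $I^k$ by the last $i\in\{0,\dots,N-1\}$, if there is one, for which they are regular at time $iT$. By (5),
$$c_{NT}(I^k)\le e^{\beta TN}+\frac Wc\sum_{i=0}^{N-1}\operatorname{Vol}(F^{iT}\sigma)\,e^{\beta T(N-i-1)}.\tag{6}$$
If also $\beta>v_k$, this gives $w_k\le\beta$. Hence $w_k\le\max\{v_k,w_{k-1}+a\}$.

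### The bound by entropy

Assume now that $\beta>\max\{H_k,w_{k-1}+a\}$. For each $\varepsilon>0$ there is $C(\varepsilon)\ge1$ such that $N(\tau,n,\varepsilon)\le C(\varepsilon)e^{\beta n}$ for all $n$ and all unit $k$-disks $\tau$. Put $C_1=\lceil\sqrt k/\rho\rceil^k$.

Fix an integer $J\ge1$. Choose positive integers $L_1<\dots<L_{J+1}$ and numbers $\varepsilon_p$ recursively, so that
$$L_1\ge J\log C_1,\qquad\varepsilon_p=\tfrac12\theta\rho\,\Lambda^{-L_pT},\qquad L_{p+1}\ge J\log\big(WC(\varepsilon_p)\big).$$

For $E\subset\{0,\dots,N\}$, let $A_E$ be the set of $t$ such that, for $0\le i\le N$, the point $t$ is regular at time $iT$ exactly when $i\in E$. By (5), $c_{NT}(A_\emptyset)\le e^{\beta TN}$.

Let $E\ne\emptyset$. A *gap* is an interval between consecutive elements of $E$. By the pigeonhole principle, there is $p\le J$ such that the gaps with length in $(L_p,L_{p+1}]$ have total length at most $N/J$. Call these gaps *medium*, and call the gaps longer than $L_{p+1}$ *long*.

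Cutting $E$ at the long gaps gives at most $1+N/L_{p+1}$ *blocks*. Cutting it at both the long and the medium gaps gives at most $1+N/L_1$ *clusters*.

*Crossing a cluster.* Let a cluster have first element $i$ and last element $i'$. Suppose $A\subset A_E$ satisfies $\operatorname{diam}F^{lT}\sigma(A)\le\varepsilon_p$ for $i\le l\le i'$. We claim that
$$c_{i'T}(A)\le C_1\,c_{iT}(A).\tag{7}$$

Cover $A$ by at most $C_1c_{iT}(A)$ nonempty subsets $A'$ of $d_{iT}$-diameter at most $\rho$. Fix one of them and a point $t\in A'$. We show that $A'\subset B_{lT}(t,\rho)$ for every $l$ in the cluster.

This holds for $l=i$. Suppose it holds for $l$, and let $l'\le l+L_p$ be the next element of the cluster. For $t'\in A'$, Lemma 10(ii) gives
$$d_{l'T}(t,t')\le\Lambda^{L_pT}d_{lT}(t,t')\le\Lambda^{L_pT}\cdot2\varepsilon_p/\theta=\rho.$$
So it holds for $l'$. At $l=i'$, Lemma 10(i) places $A'$ in a single chart. This proves (7).

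*Crossing a block.* Let a block run from $i$ to $i'$. Suppose it contains $\nu$ clusters, and that its medium gaps have total length $g$.

Take an optimal cover of $A_E$ by $iT$-charts $\psi$. Apply the definition of $C(\varepsilon_p)$ to each unit disk $F^{iT}\sigma\psi$. This splits $A_E\cap\psi(I^k)$ into at most $C(\varepsilon_p)e^{\beta T(i'-i)}$ sets $A$ with
$$c_{iT}(A)\le1,\qquad \operatorname{diam}F^{lT}\sigma(A)\le\varepsilon_p\quad(i\le l\le i').$$
For each such $A$, use (7) on the clusters and the first bound of (5) on the medium gaps. Summing over the sets $A$ gives
$$c_{i'T}(A_E)\le C(\varepsilon_p)\,e^{\beta T(i'-i)}\,C_1^\nu W^g\,c_{iT}(A_E).$$

*The remaining intervals.* By (5), crossing a long gap, or the interval $[\max E,N]$, multiplies the count by at most $We^{\beta TL}$, where $L$ is its length. Crossing $[0,\min E]$ multiplies it by at most $e^{\beta T\min E}$.

Multiplying all these estimates gives
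$$c_{NT}(A_E)\le e^{\beta TN}\big(WC(\varepsilon_p)\big)^{1+N/L_{p+1}}C_1^{1+N/L_1}W^{N/J}\le C'e^{\beta TN+(2+\log W)N/J},$$
where $C'$ does not depend on $N$, $E$ or $\sigma$. Summing over the $2^{N+1}$ sets $E$ yields
$$w_k\le\beta+\frac{\log2}T+\frac{2+\log W}{JT}.$$
Let $J\to\infty$, then $T\to\infty$, and then let $\beta$ decrease to $\max\{H_k,w_{k-1}+a\}$. This completes the proofs of Proposition 6 and Theorem 1. ∎

## 6. Proofs of Corollary 2 and Theorem 3

**Corollary 2(a)** follows from Theorem 1, since $H_0=0$ and $H_j\le h$.

**Proof of Theorem 3.** Cover $M$ by finitely many embedded unit $d$-disks $\varphi$. The norm $\|\wedge^kD(f^n\varphi)\|$ is at most the sum of the Jacobians of $f^n\varphi$ along the coordinate $k$-planes. Restrictions of $\varphi$ to slices parallel to these planes are unit $k$-disks. As in [Z1], Fubini's theorem gives
$$\limsup_n\tfrac1n\log\int_M\|\wedge^kDf^n\|\le v_k(f).\tag{8}$$

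For an invertible linear map $A$ in dimension $d$, singular values show that $\|\wedge^kA\|=|\det A|\,\|\wedge^{d-k}A^{-1}\|$. A change of variables therefore gives
$$\int_M\|\wedge^kDf^n\|=\int_M\|\wedge^{d-k}Df^{-n}\|.\tag{9}$$

Take $u$ and $s$ realizing $\Theta$. For $k\le u$, apply (8) and Corollary 2(a) to $f$. For $k>u$ we have $d-k\le s$, so we use (9) and apply them to $f^{-1}$. In both cases the growth rate is at most $\max\{h,\Theta\}$. Together with (1), this proves the general statement.

For $d=3$, take $u=s=1$. For $d=2$, take $(u,s)=(1,0)$ or $(0,1)$.

It remains to obtain the lower bound with integrand $\|Df^n\|$ when $d=2$. The integrals for $k=0$ and $k=2$ equal $\operatorname{vol}M$, which settles the case $h>0$. If $h=0$, the hypothesis and (9) allow us to assume $\lambda(f)=0$. The lower bound then follows from
$$\operatorname{vol}M\le\int\|Df^n\|^2\le\|Df^n\|_\infty\int\|Df^n\|.\qquad∎$$

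**Proof of Corollary 2(b).** Theorem 1 gives $\max\{v_1,\lambda/r\}=\max\{H_1,\lambda/r\}$. So for the first assertion it suffices to show $v_1\ge\lambda/r$.

Put $\alpha'=\min\{1,r-1\}$ and fix $\eta>0$. By submultiplicativity, for each $n$ there is a unit speed geodesic $\zeta$ with $|(f^n\zeta)'(0)|\ge e^{\lambda n}$. By the chain rule, $(f^n\zeta)'$ has $\alpha'$-Hölder constant at most $C_\eta e^{((1+\alpha')\lambda+\alpha'\eta)n}$. Hence $|(f^n\zeta)'|\ge e^{\lambda n}/2$ on $[-\delta,\delta]$, where $\delta=c_\eta e^{-(\lambda+\eta)n}$.

For a small fixed $c>0$ and large $n$, the curve $\sigma(t)=\zeta(\delta\sin(c\,\delta^{-1/r}t))$ is a unit disk. It satisfies $\operatorname{Vol}(f^n\sigma)\ge c'\delta^{1-1/r}e^{\lambda n}$. Letting $n\to\infty$ and then $\eta\to0$ gives $v_1\ge\lambda/r$.

For a surface diffeomorphism with $h>0$, (1) and (8) also give $v_1\ge h$. This proves the second assertion. ∎

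**Proof of Corollary 2(c).** Real homology is spanned by cycles $z$ that are finite combinations of smooth unit $k$-disks. For a closed $k$-form $\omega$, we have $|\int_z(f^n)^*\omega|\le C\sup_\sigma\operatorname{Vol}(f^n\sigma)$. By de Rham's theorem, $\log\varrho_k\le v_k\le\max\{h,\Theta_k\}$. ∎

**Proof of Corollary 2(d).** The upper bound is (a), applied to the disk $\sigma=\mathrm{id}$. For the lower bound we may assume $h>0$.

Misiurewicz's theorem [Mis] gives integers $p,q$ with $\frac1q\log p$ arbitrarily close to $h$, and an interval $J$ containing $p$ subintervals with disjoint interiors whose $f^q$-images each cover $J$. Hence $\int|(f^{qn})'|\ge p^n|J|$. The inequality $\int|(f^{n+1})'|\le\|f'\|_\infty\int|(f^n)'|$ handles the intermediate times. ∎

## 7. Proof of Theorem 4

We place small oscillations on a homoclinic loop, in the spirit of the examples in [Y87, Buz14]. Making the oscillations one-sided keeps the entropy zero.

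**Construction.** Take a Morse function $E$ on $S^2$ with one minimum, two maxima, and one saddle at level 0. Choose coordinates near the saddle in which $E=\lambda xy$, and an area form equal to $dx\wedge dy$ there. Let $\varphi^t$ be the Hamiltonian flow of $E$.

The zero level is a figure eight. Fix one of its loops. For small $e>0$, the orbit at level $e$ along this loop is periodic and passes once near the saddle. Its period is continuous in $e$ and satisfies
$$\tau(e)=\lambda^{-1}\log(1/e)+O(1).$$
Take a thin flow box around a piece of the loop, with coordinates $(s,E)\in[0,1]\times(-e_*,e_*)$, in which the flow is translation in $s$. Fix $B>1$ such that $\tau(e)-\tau(Be)\ge3$ whenever $0<Be\le e_*/2$.

For small $c>0$, choose disjoint intervals in $[1/4,3/4]$ of lengths $l_i=c/(i\log^2(i+1))$, $i\ge1$. On the $i$-th interval place a rescaled copy of a fixed smooth nonnegative bump, with height $\delta_i=l_i^r/\log(i+2)$. The bumps have disjoint supports and their $C^r$ norms tend to 0, so their sum $b$ is $C^r$. The heights decrease, and $\delta_N=N^{-r+o(1)}$.

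Let $\chi\ge0$ be smooth, compactly supported in $(-e_*,e_*)$, and equal to 1 on $[-e_*/2,e_*/2]$. For small $c$ we have $\delta_1\le e_*/2$, and
$$g(s,E)=(s,E+\chi(E)b(s))$$
extends by the identity to a $C^r$ diffeomorphism of $S^2$. Put $f=\varphi^1\circ g$.

**Entropy and exponents.** We have $E\circ f\ge E$, with equality exactly on $\operatorname{Fix}(g)$. So every $f$-invariant probability measure is carried by $\operatorname{Fix}(g)$. On this set $Dg=\mathrm{Id}$, because the nonnegative function $\chi b$ has zero derivative at its zeros. Thus every ergodic measure of $f$ is an ergodic measure of $\varphi^1$ with the same Lyapunov exponents.

These exponents are $\pm\lambda$ at the saddle and zero at the extrema. For any other ergodic measure, the exponent along the flow is zero by recurrence, and the other is zero by area preservation.

Ruelle's inequality and the variational principle give $h_{\rm top}(f)=0$. The uniform growth rate of $\|Df^{\pm n}\|$ is the supremum of the top exponents of the ergodic measures of $f^{\pm1}$ [Sch]. Hence $\lambda(f^{\pm1})=\lambda$.

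**Growth.** An *$e$-crossing* is a path in $[0,1]\times(0,e]$ joining the sides $s=0$ and $s=1$. Put $n(e)=\lfloor\tau(e)\rfloor-1$.

*Claim.* If $Be\le\delta_N$, then every $e$-crossing has $N$ subpaths, with disjoint interiors, whose $f^{n(e)}$-images are $Be$-crossings.

For each of the first $N$ bumps, take a subpath lying over its interval and joining a zero of $b$ to the top of the bump. Along its $g$-image, $E$ goes from at most $e$ to at least $Be$. Restrict to a piece of this image on which $E$ runs from $e$ to $Be$ and stays in $[e,Be]$.

On this piece, the function $s'=s+n(e)-\tau(E)$ is at most 0 at one end and at least 1 at the other. Restrict again, so that $s'$ runs from 0 to 1 and stays in $[0,1]$.

For the remaining points we have $1\le s+i\le\tau(E)$ whenever $1\le i<n(e)$. So their intermediate iterates avoid the support of $g$. The $f^{n(e)}$-image of the corresponding subpath is therefore the path $(s',E)$, which is a $Be$-crossing. This proves the claim.

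Fix $j\ge1$ and put $e_0=B^{-j}\delta_N$. Apply the claim $j$ times to each segment $[0,1]\times\{E\}$ with $0<E\le e_0$. At time
$$n_N=\sum_{i=0}^{j-1}n(B^ie_0)=\big(jr/\lambda+o(1)\big)\log N,$$
the image of each segment has length at least a constant times $N^j$. Integrating over $E$ gives
$$\int\|Df^{n_N}\|\ge N^{j-r+o(1)}.$$

For every large $n$ there is $N$ with $n\le n_N\le(1+o(1))n$, and $\int\|Df^{n_N}\|\le\|Df\|_\infty^{n_N-n}\int\|Df^n\|$. Hence
$$\liminf_n\tfrac1n\log\int\|Df^n\|\ge\frac\lambda r\Big(1-\frac rj\Big).$$
Let $j\to\infty$. Theorem 3 gives the matching upper bound.

**Consequences.** Let $A$ be a hyperbolic automorphism of $\mathbb T^2$, with entropy $h_A$.

(a) Given $0<c<1$, take $\lambda=rh_A/c$. The disjoint union of $f$ and $A$ has entropy $c\lambda/r$, and both its derivative growth rates equal $\lambda$. Its integral grows at rate $\lambda/r$, so (2) fails. For dimension 3, take the product with the identity of a circle.

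(b) Take $\lambda=h_A$. The entropy of $A\times f$ and both its derivative growth rates equal $\lambda$. The integral of $\|\wedge^2D(A\times f)^n\|$ grows at rate at least $\lambda+\lambda/r$. For $d>4$, take the product with the identity of a torus.

(c) Again take $\lambda=h_A$, and consider the product of $j$ copies of $A$ and $k-j$ copies of $f$. By (8), $v_k\ge j\lambda+(k-j)\lambda/r$. On the other hand, $H_i\le h=j\lambda$, and $H_i\le i\lambda$ by subdivision. So every term $H_i+(k-i)\lambda/r$ with $i\ne j$ is strictly smaller than $v_k$. ∎

## 8. Proof of Theorem 5

Yomdin's theorem gives $\gamma_j\le h_j\le h_k$ for $j\le k$ [Y87, Buz09]. For the converse we adapt a compactness argument from [Buz09].

Fix a smooth compactly supported extension $F$ of $f$, and $\Lambda\ge\max\{2,\|DF\|_\infty\}$. Take an integer $r\ge3$ and put $K=\Lambda^{2/(r-1)}$. We prove that, for $k\ge1$,
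$$w_k\le\max\{\gamma_k,w_{k-1}+a\}+ka.\tag{10}$$
This suffices by induction on $k$, because $h_k\le H_k\le w_k$ and $a\to0$ as $r\to\infty$.

*Smooth models.* Fix a smooth map $\chi:\mathbb R^k\to\mathbb R^k$ with small range that equals the identity near 0. Let $\mathcal S$ be the family of smooth disks
$$t'\mapsto\pi\big(P(t+\chi(t'-t))\big).$$
Here $t\in I^k$, and $P$ is a polynomial of degree at most $r-1$ with $P(t)\in M$ whose derivatives at $t$ have norm at most 1. This family is compact in the $C^r$ topology.

For each unit $k$-disk $\sigma$ and each $t$, some $\tau_t\in\mathcal S$ has the same $(r-1)$-jet at $t$ as $\sigma$. Since $\operatorname{Lip}(DF^i)\le C\Lambda^{2i}$, Taylor's formula gives
$$\|D(F^i\sigma)_{t'}-D(F^i\tau_t)_{t'}\|\le C\Lambda^{2i}|t'-t|^{r-1}.$$
By the choice of $K$, it follows that
$$\|\xi\|_n^\sigma\le C\|\xi\|_n^{\tau_t}\quad\text{at all $t'$ with }|t'-t|\le(1+3\sqrt k)K^{-n}.\tag{11}$$

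*Compactness.* Let $\beta>\max\{\gamma_k,w_{k-1}+a\}$, and fix an integer $n_*\ge1$. Subdivide $\tau\in\mathcal S$ into unit disks and apply (6) with a slightly smaller $\beta$. For some $n\ge n_*$, this covers $I^k$ by at most $e^{\beta n}$ sets of $d_n^\tau$-diameter at most $\sqrt k$.

For disks $C^1$-close to $\tau$, the same sets have diameter at most $2\sqrt k$. By compactness there is $n^*$ such that every $\tau\in\mathcal S$ has such a cover, with diameter bound $2\sqrt k$, at some time $n(\tau)\in[n_*,n^*]$.

*Counting.* Let $\sigma$ be a unit $k$-disk. The points $t$ with $n(\tau_t)=n$ are covered by at most $CK^{kn}$ Euclidean balls of radius $K^{-n}$ centred at such points. By (11), each of these balls is covered by at most $e^{\beta n}$ $d_n^\sigma$-balls of bounded radius.

By Lemma 8, these points are thus covered by at most $C_\eta e^{(\beta+ka+\eta)n}$ $n$-charts, where $C_\eta$ does not depend on $n_*$. Refinement gives, for $N\ge n^*$,
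$$W_k(N)\le\sum_{n=n_*}^{n^*}C_\eta e^{(\beta+ka+\eta)n}\,W_k(N-n).$$
Choose $n_*$ with $\sum_{n\ge n_*}C_\eta e^{-\eta n}\le1$. Induction on $N$ then gives $w_k\le\beta+ka+2\eta$. This proves (10). ∎

## References

- [BCS] J. Buzzi, S. Crovisier, O. Sarig, Continuity properties of Lyapunov exponents for surface diffeomorphisms, *Invent. Math.* 230 (2022).
- [BLT] D. Burguet, G. Liao, Y. Tong, Entropic continuity of Lyapunov exponents in arbitrary dimension, arXiv:2611.34165.
- [Bur08] D. Burguet, A proof of Yomdin–Gromov's algebraic lemma, *Israel J. Math.* 168 (2008).
- [Bur24] D. Burguet, Maximal measure and entropic continuity of Lyapunov exponents for $C^r$ surface diffeomorphisms with large entropy, *Ann. Henri Poincaré* 25 (2024).
- [Buz09] J. Buzzi, Dimensional entropies and semi-uniform hyperbolicity, in *New Trends in Mathematical Physics*, Springer, 2009; arXiv:1102.0612.
- [Buz14] J. Buzzi, $C^r$ surface diffeomorphisms with no maximal entropy measure, *Ergodic Theory Dynam. Systems* 34 (2014).
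- [DL] A. Delplanque, H. Li, Strong positive recurrence for strongly entropy expanding maps, arXiv:2610.29814.
- [Gro] M. Gromov, Entropy, homology and semialgebraic geometry, *Astérisque* 145–146 (1987).
- [Koz] O. Kozlovski, An integral formula for topological entropy of $C^\infty$ maps, *Ergodic Theory Dynam. Systems* 18 (1998).
- [Mis] M. Misiurewicz, Horseshoes for mappings of the interval, *Bull. Acad. Polon. Sci.* 27 (1979).
- [New] S. Newhouse, Entropy and volume, *Ergodic Theory Dynam. Systems* 8* (1988).
- [Prz] F. Przytycki, An upper estimation for topological entropy of diffeomorphisms, *Invent. Math.* 59 (1980).
- [PW] J. Pila, A. Wilkie, The rational points of a definable set, *Duke Math. J.* 133 (2006).
- [Sch] S. Schreiber, On growth rates of subadditive functions for semiflows, *J. Differential Equations* 148 (1998).
- [Y83] Y. Yomdin, The geometry of critical and near-critical values of differentiable mappings, *Math. Ann.* 264 (1983).
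- [Y87] Y. Yomdin, Volume growth and entropy, and its addendum, $C^k$-resolution of semialgebraic mappings, *Israel J. Math.* 57 (1987).
- [Z1] Y. Zang, Entropy formula for surface diffeomorphisms, arXiv:2602.10033.
- [Z2] Y. Zang, Unstable entropy and volume growth for partially hyperbolic diffeomorphisms, arXiv:2611.13682.
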